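\documentclass[11pt]{amsart}

\usepackage{a4wide,amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=black,urlcolor=black,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm}{Theorem}
\newtheorem*{nit}{New Intersection Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\roman*)},leftmargin=5ex}
\setlist[itemize]{leftmargin=4ex}

\let\ges\geqslant
\let\les\leqslant
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\cE}{{\mathcal E}}
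\newcommand{\cG}{{\mathcal G}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Sch}{{\mathbf S}}
\newcommand{\RG}{{\mathbf R\Gamma}}
\newcommand{\Lot}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\chr}{char}

\begin{document}

\title{Singularities of small embedding codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Cohen--Macaulay isolated singularity is a complete intersection once its dimension exceeds an explicit function of its codimension. This is the qualitative form of Hartshorne's local conjecture for Cohen--Macaulay rings. It holds in every characteristic, mixed characteristic included, and the same is true for Du Bois and for $F$-injective singularities. The proof rests on a bound for the height of the primes at which the Betti numbers of a finite free complex can jump.
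\end{abstract}

\maketitle

\section*{Introduction}

Besides his conjecture on smooth projective varieties, Hartshorne~\cite[\S5]{hart-conj} proposed the following local statement. Let $Q$ be a regular local ring of dimension $N$, and let $I$ be a prime ideal of height $c$ such that $R=Q/I$ has an isolated singularity. If $N>3c+1$, then $R$ should be a complete intersection. The qualitative form of the conjecture asks for the same conclusion when $N$ exceeds \emph{some} function of $c$.

For Cohen--Macaulay rings, the classical evidence comes from structure theorems:
\begin{itemize}
\item the Hilbert--Burch theorem in codimension two, and the theorem of Buchsbaum--Eisenbud~\cite{be} for Gorenstein rings of codimension three;
\item the work of Huneke--Ulrich~\cite{hu} on the linkage class of a complete intersection, which contains both cases.
\end{itemize}
Hartshorne--Ogus~\cite{ho} studied the weaker property of factoriality. For cones over projective manifolds there are criteria in every codimension, by Barth--Van de Ven~\cite{barth}, Bertram--Ein--Lazarsfeld~\cite{bel} and Erman--Sam--Snowden~\cite{ess}, but they involve the degree of the variety or of its equations. For Cohen--Macaulay local rings of codimension $c\ges4$, we know of no published bound which depends on $c$ alone.

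In this article we prove such a bound. For $c\ges2$, put
\begin{equation}\label{eq:gamma}
\gamma(c):=
\begin{cases}
4^{c-1}+2^{c-1}&\text{if the residue characteristic is $0$ or larger than $2^c$,}\\
9\cdot4^{c-2}+2^{c-1}&\text{otherwise.}
\end{cases}
\end{equation}

\begin{thm}[cf.~\ref{thm:gap},~\ref{thm:dubois}]
Let $Q$ be a regular local ring of dimension $N$, and let $I$ be a prime of height $c\ges2$ such that $R=Q/I$ is regular away from its closed point. Then $R$ is a complete intersection in each of the following cases:
\begin{itemize}
\item $R$ is Cohen--Macaulay and $N>(c-1)\gamma(c)$;
\item $R$ is Du Bois (for instance, log canonical) or $F$-injective, and $N>(2c-2)\gamma(c)$.
\end{itemize}
\end{thm}

In the second case, $Q$ is understood to be essentially of finite type over $\mathbb C$, respectively of characteristic $p$. In the first case it need not contain a field. There is no grading, and nothing is assumed about the multiplicity of $R$ or the number of generators of $I$. It suffices that $R$ be locally a complete intersection on its punctured spectrum, and the Cohen--Macaulay property can be replaced by a long enough run of vanishing local cohomology modules. The full conjecture is not proved here: our bound is exponential in $c$, and a hypothesis on local cohomology remains.

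The theorem follows from a general property of complexes. Let $F$ be a finite free complex over a local ring. If the Betti numbers of $F$ jump at the closed point, then the maximal ideal is minimal over an ideal of minors of the differentials. This bounds the dimension of the ring in terms of the ranks of the terms of $F$, which are unknown in our situation. We show that these ranks can be left out.

\begin{thm}[cf.~\ref{thm:jump}]
Let $F$ be a finite free complex of length $w$ over a Noetherian local ring $Q$ of positive dimension. Let $a$ and $b$ be the largest values, on the punctured spectrum, of the sums of its even and of its odd Betti numbers. If these sums are larger at the closed point, then
$$
\dim Q\les w\cdot\Big((a+1)(b+1)+\tfrac58\big(a(a+1)+b(b+1)\big)\Big).
$$
In residue characteristic zero, one has $\dim Q\les w(a+1)(b+1)$.
\end{thm}

For $w=1$, the last inequality is the bound of Eagon--Northcott~\cite{en} for the height of a determinantal ideal. For $a=b=0$, it is the New Intersection Theorem of Peskine--Szpiro~\cite{ps}, Hochster and Roberts~\cite{rob}. We reduce to the latter case by applying a Schur functor which annihilates every fibre of $F$ except the closed one.

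Schur functors of complexes go back to Nielsen~\cite{niel} and Akin--Buchsbaum--Weyman~\cite{abw}, and Deligne~\cite{del} used their vanishing to measure the size of an object in a tensor category. Exterior and symmetric powers of resolutions and monads were used in splitting problems by Kumar--Peterson--Rao~\cite{kpr} and Malaspina--Rao~\cite{mr}, and in Walker's lower bound for Betti numbers~\cite{walk}. When the residue characteristic is small, the characteristic-free Schur complexes do not respect homotopies. We avoid them by using partitions whose hook lengths are all invertible.


\section{Jumps of Betti numbers}\label{sct:jump}

\begin{notation}\label{not:F}
Throughout, $(Q,\fm,k)$ is a Noetherian local ring of dimension $N\ges1$, and $U:=\Spec Q\setminus\{\fm\}$. A \emph{finite free complex} is a bounded complex $F$ of finitely generated free $Q$-modules, indexed homologically. It has \emph{length at most $w$} if its non-zero terms lie in $w+1$ consecutive degrees. For a prime $\fp$ with residue field $\kappa(\fp)$, we set
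$$
\beta_i(\fp):=\dim_{\kappa(\fp)}H_i\big(F\otimes\kappa(\fp)\big),\qquad
\beta_+(\fp):=\sum_{i\text{ even}}\beta_i(\fp),\qquad
\beta_-(\fp):=\sum_{i\text{ odd}}\beta_i(\fp).
$$
For integers $a,b\ges0$, we define
\begin{equation}\label{eq:tau}
\tau(a,b):=
\begin{cases}
(a+1)(b+1)&\text{if $\chr k=0$ or $\chr k>a+b+1$,}\\[.5ex]
(a+1)(b+1)+\frac58\big(a(a+1)+b(b+1)\big)&\text{otherwise.}
\end{cases}
\end{equation}
Thus the constant~\eqref{eq:gamma} is $\gamma(c)=\tau(2^{c-1},2^{c-1}-1)$.
\end{notation}

The complex $F$ is the direct sum of a contractible complex and of a \emph{minimal} one, whose differentials vanish modulo $\fm$. The terms of the minimal summand have ranks $\beta_i(\fm)$. Consequently, for every prime $\fp$,
\begin{equation}\label{eq:semi}
\beta_i(\fp)\les\beta_i(\fm)\quad\text{for all $i$},\qquad
\beta_+(\fp)-\beta_-(\fp)=\beta_+(\fm)-\beta_-(\fm).
\end{equation}
In particular, $\beta_+$ and $\beta_-$ attain their maxima over $U$ at the same primes. The same decomposition over $Q_\fp$ shows that $F_\fp$ is exact if and only if $F\otimes\kappa(\fp)$ is exact.

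We use the following theorem of Roberts~\cite{rob}. Over a Cohen--Macaulay ring, which is the only case needed in Section~\ref{sct:hart}, it already follows from the acyclicity lemma of~\cite{ps}.

\begin{nit}
Let $G$ be a finite free complex over $Q$, of length at most $\ell$. If $G_\fp$ is exact for all $\fp\in U$, and $G$ is not exact, then $N\les\ell$.
\end{nit}

The facts about partitions which we need are collected in Appendix~\ref{sct:young}. For a partition $\lambda$ of $n$, we denote by $c_\lambda\in\ZZ[\fS_n]$ a Young symmetrizer and by $h_\lambda$ the product of the hook lengths, so that $c_\lambda^2=h_\lambda c_\lambda$.

\begin{definition}\label{def:schur}
We call $\lambda$ \emph{admissible} if $h_\lambda$ is non-zero in $k$. In this case $h_\lambda$ is a unit of $Q$, and $\varepsilon_\lambda:=h_\lambda^{-1}c_\lambda$ is an idempotent of the group ring of $\fS_n$ over $Q$. The group $\fS_n$ acts on $F^{\otimes n}$ by chain maps, permuting the factors with the Koszul sign rule. We put
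$$\Sch_\lambda F:=\varepsilon_\lambda\cdot F^{\otimes n}.$$
\end{definition}

\begin{lemma}\label{lm:schur}
Let $F$ have length at most $w$, and let $\lambda$ be an admissible partition of $n$.
\begin{enumerate}
\item $\Sch_\lambda F$ is a finite free complex of length at most $nw$.
\item For any prime $\fp$, the complex $(\Sch_\lambda F)_\fp$ is exact if and only if $\lambda_{\beta_+(\fp)+1}>\beta_-(\fp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The complex $\Sch_\lambda F$ is a direct summand of $F^{\otimes n}$, which has length at most $nw$. Its terms are finitely generated and projective, hence free.

(ii) Let $\kappa=\kappa(\fp)$ and $V:=H_*(F\otimes\kappa)$. The K\"unneth isomorphism $V^{\otimes n}\to H_*(F^{\otimes n}\otimes\kappa)$ is $\fS_n$-equivariant, for the action on $V^{\otimes n}$ with Koszul signs. Taking the image of an idempotent commutes with base change and with homology. Therefore
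$$
H_*\big((\Sch_\lambda F)\otimes\kappa\big)\cong\varepsilon_\lambda\cdot V^{\otimes n}.
$$
The integer $h_\lambda$ is invertible in $\kappa$, because it is a unit of $Q$. The even and odd parts of $V$ have dimensions $\beta_+(\fp)$ and $\beta_-(\fp)$, so the claim follows from Proposition~\ref{prop:hook}.
\end{proof}

\begin{theorem}\label{thm:jump}
Let $F$ be a finite free complex over $Q$, of length at most $w$. Let $\fq\in U$ be a prime at which $\beta_+$ attains its maximum over $U$, and put $a:=\beta_+(\fq)$, $b:=\beta_-(\fq)$. If
$$N>w\cdot\tau(a,b),$$
then $\beta_i(\fm)=\beta_i(\fq)$ for all $i$.
\end{theorem}

\begin{proof}
Suppose that the conclusion fails. By~\eqref{eq:semi}, we have $\beta_+(\fm)\ges a+1$ and $\beta_-(\fm)\ges b+1$. Proposition~\ref{prop:core} provides an admissible partition $\lambda$ with
$$
\lambda_{a+1}\ges b+1\ges\lambda_{a+2},\qquad|\lambda|\les\tau(a,b).
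$$
Let $G:=\Sch_\lambda F$. We apply Lemma~\ref{lm:schur}(ii) at every prime.
\begin{itemize}
\item For $\fp\in U$, we have $\lambda_{\beta_+(\fp)+1}\ges\lambda_{a+1}>b\ges\beta_-(\fp)$. Hence $G_\fp$ is exact.
\item At the closed point, we have $\lambda_{\beta_+(\fm)+1}\les\lambda_{a+2}\les b+1\les\beta_-(\fm)$. Hence $G$ is not exact.
\end{itemize}
The New Intersection Theorem gives $N\les|\lambda|\cdot w\les w\cdot\tau(a,b)$, contrary to the hypothesis.
\end{proof}

\begin{remark}
In residue characteristic zero, the inequality is optimal for $w=1$ and for $a=b=0$. For the first case, take the generic matrix of size $(a+1)\times(b+1)$, localized at the origin. For the second, take the Koszul complex on a system of parameters.
\end{remark}


\section{Applications}\label{sct:appl}

To use Theorem~\ref{thm:jump}, one needs a sheaf on $U$ whose local Betti numbers are known, and a short complex on $\Spec Q$ which extends it. We describe two sources of such complexes.

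\subsection{Ideals of finite projective dimension}

Here the ring $Q$ is arbitrary.

\begin{theorem}\label{thm:pd}
Let $I\subset Q$ be an ideal such that $\dim Q/I>0$ and $\pd_Q I=w<\infty$. Let $c\ges2$, and suppose that $I_\fp$ is generated by a regular sequence of length $c$, for every $\fp\in U$ containing $I$. If $N>w\cdot\gamma(c)$, then $I$ is generated by a regular sequence of length $c$.
\end{theorem}

\begin{proof}
Let $F$ be the minimal free resolution of $I$. If $\fp$ does not contain $I$, then $I_\fp$ is free of rank one. If $\fp\in U$ contains $I$, the Koszul complex gives
\begin{equation}\label{eq:koszul}
\beta_i(\fp)=\binom{c}{i+1}\quad(i\ges0),\qquad\beta_+(\fp)=2^{c-1},\qquad\beta_-(\fp)=2^{c-1}-1.
\end{equation}
Primes of the second kind exist, and they maximize $\beta_+$ over $U$. By Theorem~\ref{thm:jump}, the formula~\eqref{eq:koszul} holds at $\fm$ as well. Thus $I$ has $c$ generators and $\pd_Q(Q/I)=c$.

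The Auslander--Buchsbaum formula gives $\depth Q\ges c$. By hypothesis, $\depth Q_\fp\ges c$ for the other primes containing $I$. Hence $I$ has grade at least $c$, and its $c$ generators form a regular sequence.
\end{proof}

Recall that an ideal $I$ of a Noetherian ring $A$ is \emph{perfect} if its grade equals $\pd_A(A/I)$.

\begin{corollary}\label{cor:locus}
Let $I$ be a perfect ideal of grade $c\ges2$ in a Noetherian ring $A$. Let $\fq$ be minimal among the primes containing $I$ at which $I$ is not generated by a regular sequence. Then $\fq$ has height at most $(c-1)\gamma(c)$, where $\gamma$ refers to the characteristic of $\kappa(\fq)$.
\end{corollary}

\begin{proof}
The ideal $I$ remains perfect of grade $c$ after localizing at any prime which contains it. If $\fq$ is minimal over $I$, its height is at most $c$, by the New Intersection Theorem. Otherwise, apply Theorem~\ref{thm:pd} to $I_\fq\subset A_\fq$, with $w=c-1$.
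\end{proof}

In characteristic zero and for $c=2$, the bound equals $6$. It is attained by the maximal minors of the generic $2\times3$ matrix.

\subsection{Sheaves on the punctured spectrum}

From now on, $Q$ is regular. A run of vanishing cohomology modules yields a short complex; this is a form of Horrocks' construction~\cite{horr}.

\begin{lemma}\label{lm:short}
Let $\cG$ be a non-zero coherent sheaf on $U$, and let $s\ges0$ and $m$ be integers. Suppose that $H^i(U,\cG)$ is finitely generated for $i\les s$, and vanishes for $s<i<m$. Then there is a minimal finite free complex $F$ such that:
\begin{enumerate}
\item $F_i=0$ unless $-s\les i\les N-1-m$;
\item $H_0(F)=H^0(U,\cG)$;
\item $F_\fp$ is quasi-isomorphic to $\cG_\fp$, for every $\fp\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C:=\RG(U,\cG)$, and consider the truncation triangle
$$
C'\to C\to C''\to C'[1],
$$
where $C'$ carries the cohomology of $C$ in degrees at most $s$, and $C''$ carries the rest. The cohomology of $C'$ is finitely generated and $Q$ is regular. So $C'$ is represented by a minimal finite free complex $F$, with $F_i=0$ for $i<-s$. Property (ii) is clear. Property (iii) holds because $H^0(U,\cG)$ restricts to $\cG$ on $U$, while $H^i(U,\cG)$ is supported at $\fm$ for $i>0$.

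We have $\RG_\fm(C)=0$ and $\RG_\fm(C'')=C''$. Hence $H^i_\fm(F)=H^{i-1}(C'')$, which vanishes for $i\les m$. On the other hand, $\RG_\fm(F)=F\otimes E[-N]$, where $E:=H^N_\fm(Q)$ is the injective hull of $k$. Let $h$ be the largest index with $F_h\neq0$. By minimality, the differential annihilates the socle of $F_h\otimes E$, so $H^{N-h}_\fm(F)\neq0$. Therefore $N-h\ges m+1$, which proves (i).
\end{proof}

\begin{proposition}\label{prop:bundle}
Let $\cE$ be a vector bundle of rank $r\ges1$ on $U$, with $N\ges2$. Suppose that there are integers $s,t\ges0$ such that
$$
H^i(U,\cE)=0\quad\text{for }\;s<i<N-1-t,\qquad\text{and}\qquad N>(s+t)\cdot\tau(r,0).
$$
Then $\cE$ is trivial.
\end{proposition}

\begin{proof}
The inequality implies $s\les N-2$, so the modules $H^i(U,\cE)$ with $i\les s$ are finitely generated. Lemma~\ref{lm:short} gives a minimal complex $F$ of length at most $s+t$. On $U$, its only non-zero Betti number is $\beta_0=r$. By Theorem~\ref{thm:jump} the same holds at $\fm$, so $F$ is the module $Q^r$ placed in degree zero.
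\end{proof}

When $s=0$ or $t=0$, the syzygy theorem of Evans--Griffith~\cite{eg} gives a better bound. The case $s=t=1$ was treated on projective spaces in~\cite{kpr}.


\section{Hartshorne's local conjecture}\label{sct:hart}

\subsection{The setting}

In this section we impose the following conditions.

\begin{assumption}\label{asmp:R}
\begin{enumerate}
\item The ring $Q$ is regular, of dimension $N$, and $R=Q/I$ has positive depth.
\item There is an integer $c\ges2$ such that $I_\fp$ is generated by a regular sequence of length $c$, for every $\fp\in U$ containing $I$.
\end{enumerate}
Then $I$ has height $c$, and we denote $d:=\dim R=N-c$.
\end{assumption}

Both conditions hold if $I\neq\fm$ is a prime of height $c\ges2$ and $R$ has an isolated singularity. They also hold at the vertex of the cone over a smooth projective variety of codimension $c$.

\subsection{Rings with a gap in local cohomology}

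\begin{theorem}\label{thm:gap}
Let $R$ be as in Assumption~\ref{asmp:R}. Suppose that there are integers $s,t\ges0$ such that
$$
H^i_\fm(R)=0\quad\text{for }\;s<i<d-t,\qquad\text{and}\qquad N>(c-1+s+t)\cdot\gamma(c).
$$
Then $R$ is a complete intersection. In particular, this holds if $R$ is Cohen--Macaulay and $N>(c-1)\gamma(c)$.
\end{theorem}

\begin{proof}
Let $\cG$ be the restriction to $U$ of the sheaf defined by $I$. Since $Q$ has depth $N\ges2$ and $R$ has positive depth, we have
$$
H^0(U,\cG)=I,\qquad H^i(U,\cG)\cong H^{i+1}_\fm(I)\cong H^i_\fm(R)\quad\text{for }1\les i\les N-2.
$$
Note that $d\les N-2$. Also $s<d$, because $N>6(c-1+s)$.

For $j>c$, the module $\Ext^j_Q(R,Q)$ is supported at $\fm$, by Assumption~\ref{asmp:R}(ii). By local duality, $H^i_\fm(R)$ has finite length for $i<d$. So Lemma~\ref{lm:short} applies with $m=d-t$. It yields a minimal complex $F$ of length at most $c-1+s+t$, with $H_0(F)=I$, which is quasi-isomorphic to $I$ at each point of $U$.

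The maximum of $\beta_+$ over $U$ is attained at the primes containing $I$. There the Betti numbers are given by~\eqref{eq:koszul}, and those of negative index vanish. Theorem~\ref{thm:jump} now gives
$$
F_i=0\quad\text{for }i<0,\qquad\rk F_0=c.
$$
Hence $I=H_0(F)$ is a quotient of $F_0$. Thus $I$ has height $c$ and is generated by $c$ elements. The last statement is the case $s=t=0$.
\end{proof}

Taking $s=0$, we see that a counterexample of large dimension has to be far from Cohen--Macaulay.

\begin{corollary}\label{cor:defect}
If $R$ satisfies Assumption~\ref{asmp:R} and is not a complete intersection, then
$$
\dim R-\depth R\ges\frac{N}{\gamma(c)}-c+1.
$$
\end{corollary}

\subsection{Du Bois and $F$-injective singularities}

For these classes of rings, small codimension forces the gap required above. The reason is a bound of Barth type on the local cohomological dimension. Bounds of this kind go back to Ogus~\cite{ogus} and Faltings~\cite{falt}; we give a proof of the form which we use. It relies on two facts, valid when $Q$ is regular and contains a field.
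\begin{itemize}
\item A module $H^j_I(Q)$ which is supported at $\fm$ is a direct sum of copies of $E=H^N_\fm(Q)$. This is due to Huneke--Sharp~\cite{hs} in characteristic $p$, and to Lyubeznik~\cite{lyu-fin} in characteristic zero.
\item If $\dim Q/I>0$, then $H^N_I(Q)=0$. This is the Hartshorne--Lichtenbaum theorem~\cite{hart-cd}.
\end{itemize}

\begin{lemma}\label{lm:lcd}
Let $R$ be as in Assumption~\ref{asmp:R}, and suppose that $Q$ contains a field. Then $H^j_I(Q)=0$ for all $j\ges2c$.
\end{lemma}

\begin{proof}
Let $\ell$ be the largest index with $H^\ell_I(Q)\neq0$, so $\ell<N$, and suppose that $\ell\ges2c$. Put $M:=H^c_I(Q)$. As $H^j_I(Q)=0$ for $j<c$, there is a triangle
\begin{equation}\label{eq:triangle}
M[-c]\to\RG_I(Q)\to T\to M[-c+1],
\end{equation}
where $T$ carries the cohomology in degrees $c+1,\dots,\ell$. By Assumption~\ref{asmp:R}(ii), this cohomology is supported at $\fm$. The derived tensor product with $\RG_I(Q)$ leaves both $M$ and $T$ unchanged, because they are supported in $V(I)$.

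We first tensor~\eqref{eq:triangle} by $M$ and obtain the triangle
$$
(M\Lot M)[-c]\to M\to M\Lot T.
$$
The first term has no cohomology above degree $c$, and the second has none above degree $0$. Hence $H^i(M\Lot T)=0$ for $i\ges c$, in particular for $i=\ell-c$.

Next we tensor~\eqref{eq:triangle} by $T$ and obtain the triangle
$$
(M\Lot T)[-c]\to T\to T\Lot T.
$$
By the previous step, $H^\ell(T)$ injects into $H^\ell(T\Lot T)$. Now $T$ is a successive extension of sums of copies of $E[-j]$, with $j\les\ell$, and $E\Lot T=\RG_\fm(T)[N]=T[N]$. So $T\Lot T$ has no cohomology above degree $2\ell-N$, which is smaller than $\ell$. It follows that $H^\ell(T)=0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:dubois}
Let $R$ be as in Assumption~\ref{asmp:R}. Then $R$ is a complete intersection in each of the following cases:
\begin{enumerate}
\item $Q$ is essentially of finite type over $\mathbb C$, the ring $R$ is Du Bois, and $N>(2c-2)\gamma(c)$;
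\item $Q$ has characteristic $p>0$, the ring $R$ is $F$-injective, and $N>(2c-2)\gamma(c)$;
\item $Q$ has characteristic $p>0$, the Frobenius acts injectively on $H^i_\fm(R)$ for all $i\ges2$, and $N>(2c-1)\gamma(c)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Ma--Schwede--Shimomoto~\cite{mss} proved that, when $Q/I$ is Du Bois, the natural maps $\Ext^j_Q(Q/I,Q)\to H^j_I(Q)$ are injective. By Lemma~\ref{lm:lcd} and local duality, we get $H^i_\fm(R)=0$ for $i\les N-2c=d-c$. Apply Theorem~\ref{thm:gap} with $s=0$ and $t=c-1$.

(ii), (iii) By Lyubeznik~\cite[Theorem 1.1]{lyu-van}, the module $H^{N-i}_I(Q)$ vanishes if and only if some iterate of the Frobenius is zero on $H^i_\fm(R)$. According to Lemma~\ref{lm:lcd}, this is the case for $i\les d-c$. In this range, $H^i_\fm(R)$ therefore vanishes whenever the Frobenius acts injectively on it. Apply Theorem~\ref{thm:gap} with $t=c-1$, taking $s=0$ for (ii) and $s=1$ for (iii).
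\end{proof}

Log canonical singularities are Du Bois, by Koll\'ar--Kov\'acs~\cite{kk}, so they fall under the first case. The third case has a projective consequence, in which projective normality is not assumed.

\begin{corollary}\label{cor:split}
Let $X\subset\PP^n$ be a smooth, connected, Frobenius split subvariety of codimension $c\ges2$, over an algebraically closed field of characteristic $p$. If $n\ges(2c-1)\gamma(c)$, then $X$ is a complete intersection.
\end{corollary}

\begin{proof}
Let $R$ be the local ring at the vertex of the cone over $X$, so $N=n+1$. For $i\ges2$ we have $H^i_\fm(R)=\bigoplus_jH^{i-1}(X,\cO_X(j))$. The splitting implies that each Frobenius map
$$H^{i-1}(X,\cO_X(j))\to H^{i-1}(X,\cO_X(pj))$$
is injective. By Theorem~\ref{thm:dubois}(iii), the homogeneous ideal of $X$ has $c$ generators at the vertex. By the graded Nakayama lemma, it is generated by $c$ forms.
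\end{proof}

\begin{remark}
The exponential size of $\gamma(c)$ comes from the total rank $2^c$ of the Koszul complex. Theorem~\ref{thm:jump} uses only this rank and the length of the complex, and we do not expect it to reach the linear bound predicted by Hartshorne. Without any hypothesis on local cohomology, the complexes of Lemma~\ref{lm:short} may have length close to $N$, and then Theorem~\ref{thm:jump} gives no information.
\end{remark}


\appendix

\section{Young symmetrizers}\label{sct:young}

Let $\lambda=(\lambda_1\ges\lambda_2\ges\cdots)$ be a partition of $n=|\lambda|$, and fix a tableau of shape $\lambda$. The Young symmetrizer $c_\lambda\in\ZZ[\fS_n]$ is the sum of the permutations preserving the rows, multiplied by the signed sum of those preserving the columns. By~\cite[Lemma 4.26]{fh} and the hook length formula, one has $c_\lambda^2=h_\lambda c_\lambda$, where $h_\lambda$ is the product of the hook lengths of $\lambda$.

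\begin{proposition}\label{prop:hook}
Let $\kappa$ be a field in which $h_\lambda\neq0$. Let $V$ be a graded $\kappa$-vector space, whose even and odd parts have finite dimensions $a$ and $b$, and let $\fS_n$ act on $V^{\otimes n}$ with Koszul signs. Then
$$
c_\lambda\cdot V^{\otimes n}=0\quad\Longleftrightarrow\quad\lambda_{a+1}>b.
$$
\end{proposition}

\begin{proof}
For $\kappa=\mathbb Q$, this is the hook theorem of Berele--Regev~\cite{br} and Sergeev; see also~\cite[Corollaire 1.9]{del}. In general, let $A:=\ZZ[1/h_\lambda]$, and choose a graded free $A$-module $W$ with $W\otimes_A\kappa\cong V$. The image $P$ of the idempotent $h_\lambda^{-1}c_\lambda$ on $W^{\otimes n}$ is a direct summand, hence a free $A$-module, and its formation commutes with base change. Thus $c_\lambda\cdot V^{\otimes n}=P\otimes_A\kappa$ vanishes if and only if $P\otimes_A\mathbb Q$ does.
\end{proof}

We also recall the usual encoding of partitions by sets of integers (cf.~\cite[\S2.7]{jk}). Let $S=\{s_1>s_2>\cdots\}\subset\ZZ$ be a set which is bounded above and contains all sufficiently negative integers. It defines the partition
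\begin{equation}\label{eq:maya}
\lambda_i:=\#\{x\in\ZZ\setminus S\mid x<s_i\}.
\end{equation}
The boxes of $\lambda$ correspond to the pairs $x<y$ with $x\notin S$ and $y\in S$. The hook length of such a box is $y-x$.


\section{Partitions with invertible hook lengths}\label{sct:core}

In characteristic zero, the proof of Theorem~\ref{thm:jump} uses a rectangle. In characteristic $p$ we enlarge the rectangle to a $p$-core, that is, to a partition without hook lengths divisible by $p$. The enlargement must avoid the box $(a+2,b+2)$, so that the closed fibre survives.

\begin{proposition}\label{prop:core}
For all integers $a,b\ges0$, there is a partition $\lambda$ such that $h_\lambda\neq0$ in $k$ and
$$
\lambda_{a+1}\ges b+1\ges\lambda_{a+2},\qquad|\lambda|\les\tau(a,b).
$$
\end{proposition}

\begin{proof}
The rectangle with $a+1$ rows of length $b+1$ has hook lengths at most $a+b+1$. It has the required properties if $\chr k=0$ or $\chr k>a+b+1$.

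In the remaining cases, write $p=\chr k$ as a sum $p=e+f$ of positive integers, to be chosen below. Let $P\subset\ZZ$ be the set of integers which are congruent to one of $0,1,\dots,e-1$ modulo $p$. The non-negative elements of $P$, in increasing order, and the negative elements of $\ZZ\setminus P$, in decreasing order, are respectively
$$
y_i=i+f\lfloor i/e\rfloor\quad(i\ges0),\qquad x_j=-1-j-e\lfloor j/f\rfloor\quad(j\ges0).
$$
Let $\lambda$ be the partition~\eqref{eq:maya} defined by
$$
S:=\{y_0,\dots,y_a\}\cup\big(\ZZ_{<0}\setminus\{x_0,\dots,x_b\}\big).
$$

\smallskip\noindent\underline{Hook lengths.}\quad
Take $y\in S$. If $y\in P$, then all the smaller elements of $P$ belong to $S$. If $y\notin P$, then $y<x_b$, and all the smaller integers belong to $S$. In both cases $y-p\in S$. Hence no pair $x<y$ with $x\notin S$ and $y\in S$ has difference divisible by $p$. So $p$ does not divide $h_\lambda$.

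\smallskip\noindent\underline{Shape.}\quad
The set $S$ has $a+1$ non-negative elements, so $s_{a+1}\ges0>s_{a+2}$. It omits exactly $b+1$ negative integers. Therefore $\lambda_{a+1}\ges b+1\ges\lambda_{a+2}$.

\smallskip\noindent\underline{Size.}\quad
We count the boxes according to whether $x<0\les y$, or $0\les x<y$, or $x<y<0$. This gives
$$
|\lambda|=(a+1)(b+1)+\sum_{i=0}^af\lfloor i/e\rfloor+\sum_{j=0}^be\lfloor j/f\rfloor
\les(a+1)(b+1)+\frac fe\,A+\frac ef\,B,
$$
where $A:=a(a+1)/2$ and $B:=b(b+1)/2$. Suppose that $a\ges b$, and choose $e=\lceil p/2\rceil$, $f=\lfloor p/2\rfloor$. Then $z:=e/f$ lies in $[1,2]$. The function $z\mapsto A/z+Bz$ is convex and $A\ges B$, so
$$
\frac Az+Bz\les\max\Big\{A+B,\;\frac A2+2B\Big\}\les\frac54(A+B).
$$
If $a<b$, we exchange the values of $e$ and $f$ and obtain the same bound. In both cases $|\lambda|\les\tau(a,b)$.
\end{proof}


\begin{thebibliography}{99}

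\bibitem{abw} K.~Akin, D.~Buchsbaum, J.~Weyman, \textit{Schur functors and Schur complexes}. Adv. Math. \textbf{44} (1982), 207--278.

\bibitem{barth} W.~Barth, \textit{Submanifolds of low codimension in projective space}. In: Proc. Internat. Congress of Mathematicians (Vancouver, 1974), Vol.~1, 409--413.

\bibitem{br} A.~Berele, A.~Regev, \textit{Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras}. Adv. Math. \textbf{64} (1987), 118--175.

\bibitem{bel} A.~Bertram, L.~Ein, R.~Lazarsfeld, \textit{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}. J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

\bibitem{be} D.~Buchsbaum, D.~Eisenbud, \textit{Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension $3$}. Amer. J. Math. \textbf{99} (1977), 447--485.

\bibitem{del} P.~Deligne, \textit{Cat\'egories tensorielles}. Mosc. Math. J. \textbf{2} (2002), 227--248.

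\bibitem{en} J.~Eagon, D.~Northcott, \textit{Ideals defined by matrices and a certain complex associated with them}. Proc. Roy. Soc. London Ser. A \textbf{269} (1962), 188--204.

\bibitem{ess} D.~Erman, S.~Sam, A.~Snowden, \textit{Strength and Hartshorne's conjecture in high degree}. Math. Z. \textbf{297} (2021), 1467--1471.

\bibitem{eg} E.~G.~Evans, P.~Griffith, \textit{The syzygy problem}. Ann. of Math. \textbf{114} (1981), 323--333.

\bibitem{falt} G.~Faltings, \textit{\"Uber lokale Kohomologiegruppen hoher Ordnung}. J. Reine Angew. Math. \textbf{313} (1980), 43--51.

\bibitem{fh} W.~Fulton, J.~Harris, \textit{Representation theory. A first course}. Springer, New York, 1991.

\bibitem{hart-cd} R.~Hartshorne, \textit{Cohomological dimension of algebraic varieties}. Ann. of Math. \textbf{88} (1968), 403--450.

\bibitem{hart-conj} R.~Hartshorne, \textit{Varieties of small codimension in projective space}. Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

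\bibitem{ho} R.~Hartshorne, A.~Ogus, \textit{On the factoriality of local rings of small embedding codimension}. Comm. Algebra \textbf{1} (1974), 415--437.

\bibitem{horr} G.~Horrocks, \textit{Vector bundles on the punctured spectrum of a local ring}. Proc. London Math. Soc. \textbf{14} (1964), 689--713.

\bibitem{hs} C.~Huneke, R.~Sharp, \textit{Bass numbers of local cohomology modules}. Trans. Amer. Math. Soc. \textbf{339} (1993), 765--779.

\bibitem{hu} C.~Huneke, B.~Ulrich, \textit{The structure of linkage}. Ann. of Math. \textbf{126} (1987), 277--334.

\bibitem{jk} G.~James, A.~Kerber, \textit{The representation theory of the symmetric group}. Addison-Wesley, Reading, 1981.

\bibitem{kk} J.~Koll\'ar, S.~Kov\'acs, \textit{Log canonical singularities are Du Bois}. J. Amer. Math. Soc. \textbf{23} (2010), 791--813.

\bibitem{kpr} N.~Mohan Kumar, C.~Peterson, A.~P.~Rao, \textit{Monads on projective spaces}. Manuscripta Math. \textbf{112} (2003), 183--189.

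\bibitem{lyu-fin} G.~Lyubeznik, \textit{Finiteness properties of local cohomology modules (an application of $D$-modules to commutative algebra)}. Invent. Math. \textbf{113} (1993), 41--55.

\bibitem{lyu-van} G.~Lyubeznik, \textit{On the vanishing of local cohomology in characteristic $p>0$}. Compos. Math. \textbf{142} (2006), 207--221.

\bibitem{mss} L.~Ma, K.~Schwede, K.~Shimomoto, \textit{Local cohomology of Du Bois singularities and applications to deformations in families}. Compos. Math. \textbf{153} (2017), 2147--2170.

\bibitem{mr} F.~Malaspina, A.~P.~Rao, \textit{Rank two bundles on $\PP^n$ with isolated cohomology}. Bull. Lond. Math. Soc. \textbf{55} (2023), 2493--2504.

\bibitem{niel} H.~A.~Nielsen, \textit{Tensor functors of complexes}. Aarhus University Preprint Series, 1977/78.

\bibitem{ogus} A.~Ogus, \textit{Local cohomological dimension of algebraic varieties}. Ann. of Math. \textbf{98} (1973), 327--365.

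\bibitem{ps} C.~Peskine, L.~Szpiro, \textit{Dimension projective finie et cohomologie locale}. Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{42} (1973), 47--119.

\bibitem{rob} P.~Roberts, \textit{Le th\'eor\`eme d'intersection}. C. R. Acad. Sci. Paris S\'er. I Math. \textbf{304} (1987), 177--180.

\bibitem{walk} M.~Walker, \textit{Total Betti numbers of modules of finite projective dimension}. Ann. of Math. \textbf{186} (2017), 641--646.

\end{thebibliography}

\end{document}
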